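\documentclass[leqno]{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ce}{\mathcal{C}_\epsilon}

\title{Powell-Style Derivative-Free Optimization with Optimal Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic Powell-style trust region method that finds an $\epsilon$-stationary point of a smooth function of $n$ variables with $\cO(n\epsilon^{-2})$ function evaluations. This improves the $\cO(n^{3/2}\log n\,\epsilon^{-2})$ bound of Chaudhry, Scheinberg and Sun, and tolerates the same order of noise. We then prove that the bound is optimal: for every $n\ge 8$ and every sufficiently small $\epsilon$, any algorithm needs $\Omega(n\epsilon^{-2})$ evaluations, even if it is randomized and the values are exact. Earlier lower bounds of this order required the dimension to exceed $\epsilon^{-2}$. The same construction shows that gradient descent is optimal for unconstrained problems in every fixed dimension $n\geq 8$. Finally, we show that in high dimension the noise tolerance of our method is optimal among deterministic methods, up to a logarithmic factor.
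\end{abstract}

\section{Introduction.}
We study the number of function evaluations needed to solve
\begin{equation}\label{eq:prob}
\min_{x\in\R^n}\phi(x)
\end{equation}
to first-order accuracy, that is, to reach a point with $\|\nabla\phi(x)\|\le\epsilon$. The function $\phi$ is smooth and possibly nonconvex. Its derivatives are unavailable, and its values may carry an error of size $\epsilon_f$.

Powell's trust region methods \cite{UOBYQA,NEWUOA} are among the most widely used algorithms for this task. They carry a set of interpolation points from one iteration to the next, and each iteration spends only one or two evaluations, on a trial step or on repairing the geometry of the set. Chaudhry and Scheinberg \cite{CS} proved an $\cO(n^2\epsilon^{-2})$ bound for a simplified method of this kind. Chaudhry, Scheinberg and Sun \cite{CSS} then obtained the following results for $\epsilon\ge\Omega(\sqrt{n\epsilon_f})$.
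\begin{itemize}
\item A method with quadratic models, geometry-correcting steps and the self-correcting steps of \cite{ST} needs $\cO(n^{3/2}\log n\,\epsilon^{-2})$ evaluations.
\item In random subspaces of dimension $q$, it needs $\cO(nq\log q\,\epsilon^{-2})$ evaluations in expectation. They expressed the belief that this is nearly tight.
\end{itemize}
The rate $\cO(n\epsilon^{-2})$ was known for methods that recompute a finite difference gradient at every iterate \cite{Gra,CS} and for random subspace methods \cite{CS,CR}, but not for a full-space method that maintains an interpolation set.

To describe the known lower bounds, let $L$ be the Lipschitz constant of $\nabla\phi$, let $D$ bound the initial optimality gap, and put $T=LD/\epsilon^2$. Carmon et al.\ \cite{CDHS} proved that $\Omega(T)$ gradient evaluations are needed when $n$ is polynomially large in $T$. For exact function values, an $\Omega(nT)$ bound was recently proved for $n\ge\Omega(T\log T)$, by Peng, Tang and Jia \cite{PTJ} for deterministic methods and by Xia and Yuan \cite{XY} for randomized ones. None of these results applies when $n$ is fixed and $\epsilon$ is small, which is the usual situation in model-based optimization. In that regime the complexity is $\cO(\log T)$ for $n=1$ \cite{CBS,HZ} and $\Theta(\sqrt T)$ for $n=2$ \cite{HZ}. To our knowledge, no lower bound beyond $\Omega(\sqrt T)$ was known in any fixed dimension; see the tables in \cite{ZSS}. Hollender and Zampetakis \cite{HZ} pose the case of fixed $n\geq3$ as an open problem, and Xia and Yuan \cite{XY} ask whether linear dependence on the gap becomes optimal above some dimension.

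This paper contains three results.
\begin{itemize}
\item A deterministic Powell-style method needs only $\cO(nT)$ evaluations for $\epsilon\ge\Omega(\sqrt{nL\epsilon_f})$ (Theorem~\ref{thm:upper}). It modifies the method of \cite{CSS} by keeping interpolation points longer and by protecting the points placed by geometry steps.
\item For every $n\ge8$ and every $T$ above an absolute constant, all algorithms need $\Omega(nT)$ evaluations (Theorem~\ref{thm:lower}). Thus the complexity of \eqref{eq:prob} is $\Theta(nT)$, with no relation required between $n$ and $\epsilon$. If gradients are available, it is $\Theta(T)$ (Corollary~\ref{cor:gd}).
\item For $n\ge16\log N$, no deterministic method with $N$ evaluations can guarantee an accuracy better than $\Omega(\sqrt{nL\epsilon_f/\log N})$ (Theorem~\ref{thm:noise}).
\end{itemize}
Some restriction on $n$ is necessary in the second result, since it fails for $n\le2$. We do not settle the dimensions $3\le n\le7$, and we do not remove the logarithm from the third result. The absolute constants in the second result are very poor. We report no numerical experiments.

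\subsection{Preliminaries}
We work under the assumptions of \cite{CSS}. Norms are Euclidean or spectral, and $B(x,r)$ is a closed ball.

\begin{assumption}[\textbf{Objective}]\label{as:phi}
The gradient of $\phi$ is $L$-Lipschitz continuous on $\R^n$, and the starting point satisfies $\phi(x_0)-\inf\phi\le D$.
\end{assumption}

\begin{assumption}[\textbf{Oracle}]\label{as:f}
The oracle returns values of a function $f$ with $|f(x)-\phi(x)|\le\epsilon_f$ for all $x$, where $\epsilon_f\ge0$.
\end{assumption}

An algorithm may choose each evaluation point anywhere in $\R^n$, as a measurable function of the earlier answers and, if it is randomized, of a random seed. We write $\Ce$ for the number of oracle calls up to and including the first one at a point with $\|\nabla\phi\|\le\epsilon$. An algorithm that returns a point it has not evaluated is charged one more call. The letter $C$ denotes absolute constants, which may change from line to line.

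Section~\ref{sec:alg} presents the method and its complexity. Section~\ref{sec:hard} constructs a family of hard functions, and Section~\ref{sec:lower} derives the lower bound from it. Section~\ref{sec:noise} treats the noise threshold.

\section{A geometry-correcting algorithm and its complexity.}\label{sec:alg}
Interpolation on a well-spread set of radius $\sigma$ gives the gradient with an error of order $\sqrt nL\sigma$. Moving a distance $\sqrt n\sigma$ changes the gradient by no more than this. The set therefore stays useful for about $\sqrt n$ steps of length $\sigma$, and one repair of its geometry can be charged to all of these steps. A similar reuse of Hessian approximations appears in \cite{DG}.

To exploit this we use two devices from Powell's codes \cite{NEWUOA}: a resolution $\sigma_k$, which is a floor for the trust region radius $\Delta_k$, and a base point $\bar x_k$, which may differ from the iterate $x_k$. The algorithm stores linearly independent displacements $\cY_k=\{y_1,\dots,y_n\}$ from the base point. If $Y$ is the matrix with these columns, the linear Lagrange polynomials are $\ell_j(s)=(Y^{-1}s)_j$. We measure geometry by a condition number, as in \cite{CSV}.

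\begin{definition}[Well-conditioned set]
Let $\Lambda\geq1$. The set $\cY$ is $\Lambda$-conditioned at resolution $\sigma$ if $\cY\subset B(0,\sigma)$ and $\sigma\|Y^{-1}\|\le\Lambda$.
\end{definition}

The model $m_k$ is a quadratic with Hessian $H_k$ that satisfies
\begin{equation}\label{eq:interp}
m_k(\bar x_k+y)=f(\bar x_k+y)\qquad\text{for all }y\in\cY_k\cup\{0\}.
\end{equation}
We put $g_k=\nabla m_k(x_k)$. Any symmetric $H_k$ is compatible with \eqref{eq:interp}, so it can be fitted to further stored points as in \cite{CSS}.

\begin{assumption}\label{as:tr}
There are $\kappa_{bhm}>0$ and $\kappa_{fcd}\in(0,1]$ such that $\|H_k\|\le\kappa_{bhm}$, and every trial step satisfies $\|s_k\|\le\Delta_k$ and
\begin{equation}\label{eq:cauchy}
m_k(x_k)-m_k(x_k+s_k)\ge\frac{\kappa_{fcd}}2\|g_k\|\min\Big\{\frac{\|g_k\|}{\kappa_{bhm}},\Delta_k\Big\}.
\end{equation}
\end{assumption}

\begin{algorithm}[ht]
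\caption{\textbf{Geometry-correcting algorithm with a base point}}\label{alg}
{\bf Inputs:} $x_0$, $\sigma_0>0$, $\eta_1,\gamma\in(0,1)$, $\eta_2>0$, $\Lambda\ge1$, a linearly independent set $\cY_0$.\\
{\bf Initialization:} Set $\bar x_0=x_0$, $\Delta_0=\sigma_0$, $w=0$. Evaluate $f$ at the $n+1$ interpolation points. All indices are unlocked.\\
\For{$k=0,1,2,\dots$}{
\nl Build $m_k$. If $\|g_k\|\ge\eta_2\sqrt n\sigma_k$, compute a trial step $s_k$ and
\[\rho_k=\frac{f(x_k)-f(x_k+s_k)}{m_k(x_k)-m_k(x_k+s_k)}.\]
\nl Perform the first applicable case. Quantities not mentioned are unchanged.
\begin{description}
\item[(a)] {\em Successful:} $\|g_k\|\ge\eta_2\sqrt n\sigma_k$ and $\rho_k\ge\eta_1$. Set $x_{k+1}=x_k+s_k$, add $\Delta_k$ to $w$, and choose $\Delta_{k+1}\in[\sigma_k,\gamma^{-1}\Delta_k]$. If $w\ge\sqrt n\sigma_k$, rebase.
\item[(b)] {\em Shrinking:} $\Delta_k>\sigma_k$. Set $\Delta_{k+1}=\max\{\gamma\Delta_k,\sigma_k\}$.
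\item[(c)] {\em Model improving:} $\cY_k$ is not $\Lambda$-conditioned at resolution $\sigma_k$. Choose an unlocked index $j$, replace $y_j$ by the maximizer of $\ell_j$ over $B(0,\sigma_k)$, evaluate $f$ at the new point, and lock $j$.
\item[(d)] {\em Unsuccessful:} set $\sigma_{k+1}=\Delta_{k+1}=\gamma\sigma_k$ and rebase.
\end{description}
\nl {\em Self-correction (optional):} the displacement $s$ of any evaluated point may replace any unlocked $y_j$ with $\ell_j(s)\ne0$.
}
\end{algorithm}

In Algorithm~\ref{alg}, to \emph{rebase} means to set $\bar x_{k+1}=x_{k+1}$ and $w=0$, and to unlock all indices. The new base point replaces one of the $n+1$ interpolation points whose affine Lagrange polynomial is nonzero at $x_{k+1}$. Such a point exists because these polynomials sum to one. Rebasing preserves affine independence and costs no evaluation.

The algorithm makes at most two oracle calls per iteration and does not use $L$, $\epsilon$ or $\epsilon_f$. Step 3 allows the replacement rules of \cite{CSS}, restricted to unlocked points. Always choosing $\Delta_{k+1}=\sigma_k$ in case (a) gives a method with a single radius.

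We call the iterations between two rebasings an \emph{epoch}. Within an epoch, $\sigma_k$ and $\bar x_k$ are constant, and at the start of each iteration
\begin{equation}\label{eq:near}
\|x_k-\bar x_k\|\le w<\sqrt n\sigma_k .
\end{equation}
The first lemma uses the orthogonality argument of \cite{CS}. Locking is what lets that argument survive self-correction.

\begin{lemma}[Bound on model improving iterations]\label{lem:lock}
An unlocked index exists whenever case (c) applies, and an epoch contains at most $n$ model improving iterations.
\end{lemma}
\begin{proof}
Write $\ell_j(s)=a_j^Ts$. The maximizer in case (c) is $\sigma_ka_j/\|a_j\|$. It has norm $\sigma_k$ and is orthogonal to every $y_i$ with $i\ne j$. Locked points do not change during the epoch, so they are mutually orthogonal and have norm $\sigma_k$. If all $n$ are locked, then $Y/\sigma_k$ is an orthogonal matrix and case (c) does not apply.
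\end{proof}

Put $\bar L=L+\kappa_{bhm}$ and
\[
\mu=\max\Big\{\eta_2,\frac{2(\Lambda+2)\bar L}{(1-\eta_1)\kappa_{fcd}}\Big\},\qquad
C_1=\frac1{\mu+(\Lambda+1)\bar L},\qquad
C_2=\frac{\eta_1\eta_2\kappa_{fcd}}2\min\Big\{\frac{\eta_2}{\kappa_{bhm}},1\Big\}.
\]
These constants do not depend on $n$. The next two lemmas are stated under Assumptions~\ref{as:phi}, \ref{as:f} and~\ref{as:tr}.

\begin{lemma}[Small resolution implies a successful step]\label{lem:succ}
Suppose that $\Delta_k=\sigma_k$, that $\cY_k$ is $\Lambda$-conditioned at resolution $\sigma_k$, and that
\[
2\sqrt{\epsilon_f/\bar L}\le\sigma_k\le C_1\|\nabla\phi(x_k)\|/\sqrt n .
\]
Then iteration $k$ is successful.
\end{lemma}
\begin{proof}
Write $\sigma=\sigma_k$. The error $E=m_k-\phi$ has an $\bar L$-Lipschitz gradient, and $|E|\le\epsilon_f$ at the interpolation points. Hence
$|y_j^T\nabla E(\bar x_k)|\le2\epsilon_f+\bar L\sigma^2/2\le\bar L\sigma^2$ for each $j$, and so $\|\nabla E(\bar x_k)\|\le\Lambda\bar L\sqrt n\sigma$. By \eqref{eq:near},
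\[
\|g_k-\nabla\phi(x_k)\|=\|\nabla E(x_k)\|\le(\Lambda+1)\bar L\sqrt n\sigma .
\]
It follows that $\|g_k\|\ge\mu\sqrt n\sigma\geq\eta_2\sqrt n\sigma$. Since $\mu\ge\kappa_{bhm}$, \eqref{eq:cauchy} shows that the predicted reduction is at least $\frac12\kappa_{fcd}\mu\sqrt n\sigma^2$. The actual reduction differs from it by at most
\[
|E(x_k+s_k)-E(x_k)|+2\epsilon_f\le(\Lambda+2)\bar L\sqrt n\sigma^2\le(1-\eta_1)\tfrac12\kappa_{fcd}\mu\sqrt n\sigma^2 .
\]
Thus $\rho_k\ge\eta_1$.
\end{proof}

\begin{lemma}[Progress made in an epoch]\label{lem:prog}
An epoch with resolution $\sigma$ contains at most $\lceil\sqrt n\rceil$ successful iterations. If it ends in case (a), it reduces $f$ by at least $C_2n\sigma^2$.
\end{lemma}
\begin{proof}
Each successful iteration adds at least $\sigma$ to $w$, which gives the first claim. By \eqref{eq:cauchy}, it reduces $f$ by at least $C_2\sqrt n\sigma\min\{\sqrt n\sigma,\Delta_k\}$. If the epoch ends in case (a), the radii of its successful iterations sum to at least $\sqrt n\sigma$, and hence so do these minima.
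\end{proof}

\begin{theorem}\label{thm:upper}
Let Assumptions~\ref{as:phi}, \ref{as:f} and~\ref{as:tr} hold. Let $\epsilon>0$ satisfy $\epsilon\ge\frac2{\gamma C_1}\sqrt{n\epsilon_f/\bar L}$, and suppose that $\sigma_0\ge\sigma_\epsilon:=\gamma C_1\epsilon/\sqrt n$. Then Algorithm~\ref{alg} satisfies
\[
\Ce\le n+1+5n\left(\frac{D+2\epsilon_f}{C_2(\gamma C_1\epsilon)^2}+\log_{1/\gamma}\frac{\sigma_0}{\sigma_\epsilon}+1\right).
\]
\end{theorem}
\begin{proof}
Consider the iterations before the first iterate with $\|\nabla\phi(x_k)\|\le\epsilon$. The condition on $\epsilon$ says that $\sigma_\epsilon\ge2\sqrt{\epsilon_f/\bar L}$. If $\sigma_k\ge\sigma_\epsilon$ and case (d) occurs, then Lemma~\ref{lem:succ} gives $\sigma_k>C_1\epsilon/\sqrt n$, so $\sigma_{k+1}>\sigma_\epsilon$. By induction $\sigma_k\ge\sigma_\epsilon$ throughout, and at most $\log_{1/\gamma}(\sigma_0/\sigma_\epsilon)$ epochs end in case (d).

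The values $f(x_k)$ never increase and fall by at most $D+2\epsilon_f$ in total. By Lemma~\ref{lem:prog}, at most $(D+2\epsilon_f)/(C_2n\sigma_\epsilon^2)$ epochs end in case (a). At most one epoch is unfinished. So the expression in parentheses bounds the number of epochs.

The nonnegative integer $\lceil\log_{1/\gamma}(\Delta_k/\sigma_k)\rceil$ starts at zero. It rises by at most one in case (a), falls by one in case (b), and is unchanged otherwise. Hence there are no more shrinking iterations than successful ones. By Lemmas~\ref{lem:lock} and~\ref{lem:prog}, the average number of calls per epoch is at most $2\lceil\sqrt n\rceil+2n+1\le5n$.
\end{proof}

\begin{corollary}\label{cor:upper}
Let $\eta_1,\gamma,\Lambda,\kappa_{fcd}$ be constants, $\eta_2=\Theta(L)$ and $\kappa_{bhm}=\cO(L)$. If $T\geq1$, $\epsilon\ge\Omega(\sqrt{nL\epsilon_f})$ and $\sigma_0\geq\sigma_\epsilon$, then
\[
\Ce\le\cO\big(nT+n\log(\sigma_0/\sigma_\epsilon)\big).
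\]
In particular, $\Ce\le\cO(nT)$ when $\sigma_0=\Theta(\sigma_\epsilon)$.
\end{corollary}
\begin{proof}
Here $C_1^{-1}=\Theta(L)$, $C_2=\Theta(L)$ and $L\epsilon_f/\epsilon^2=\cO(1)$.
\end{proof}

\section{Hard functions in fixed dimension.}\label{sec:hard}
Let $d=n-1\ge7$ and write $x=(t,y)\in\R\times\R^d$. We refer to the coordinate $t$ as time. Our function decreases in $t$ along the floor of a hidden tube and increases in $t$ outside it. The idea of a hidden descending path in a landscape that slopes back to its start is due to Vavasis \cite{Vav}; see also \cite{BM,HZ}.

A single tube is not enough. Its depth grows to order $T$, so smoothness forces its radius to be of order $\sqrt T$, and it can then be followed with long steps. We therefore lower the landscape around the tube in a hierarchy of nested rooms. Inside a small room the tube is shallow and can be thin. Each room is placed at random inside a much larger one, so that it is hard to find except by following the tube. A different recursive construction is used in \cite{XY} for stochastic oracles in high dimension.

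\subsection{Tubes}
Let $\lambda(u)=6u^5-15u^4+10u^3$ on $[0,1]$, extended by $0$ on the left and by $1$ on the right. Then $\lambda$ is $C^2$, $0\le\lambda'\le2$ and $\int_0^1\lambda=\frac12$. Also $\lambda'\ge\frac34$ wherever $0.1\le\lambda\le0.9$. Define
\[
\nu(y)=\sqrt{1+\|y\|^2},\qquad
\beta_{c,r}(y)=\lambda\Big(2-\frac{2\|y-c\|}r\Big),\qquad
G_{t_0,l}(t)=2\int_{-\infty}^t\lambda\Big(\frac{u-t_0}l\Big)du .
\]
The cone $\nu$ has gradient and Hessian of norm at most $1$. The bump $\beta_{c,r}$ equals $1$ on $B(c,r/2)$ and vanishes outside $B(c,r)$. The ramp $G_{t_0,l}$ has slope in $[0,2]$, vanishes for $t\le t_0$, and equals $2(t-t_0)-l$ for $t\ge t_0+l$.

Given a background $P(t,y)$, a center $c(t)$, a radius $r(t)$ and a floor $F(t)$, all of class $C^2$, put
\[
\Phi[P;c,r,F](t,y)=(1-\beta)P(t,y)+\beta\,\big(F(t)+\nu(y-c(t))\big),\qquad\beta=\beta_{c(t),r(t)}(y).
\]
The \emph{tube} is the set $\|y-c(t)\|\le r(t)$, and its \emph{wall} is the part with $\|y-c(t)\|\ge r(t)/2$. The \emph{depth} is $W=P-F-\nu(y-c)$. Outside the tube, $\Phi=P$.

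\begin{lemma}[Deep tubes have no stationary points]\label{lem:tube}
Suppose that $r\ge2$, $\|c'\|+|r'|\le\frac14$ and $|F'|\le1$, and that in the tube $\partial_tP\ge1$, $\|\nabla_yP\|\le1$ and $W\ge r$.
\begin{itemize}
\item[(i)] We have $\|\nabla\Phi\|\ge\frac25$ in the wall. If $F'=-1$, this holds in the whole tube.
\item[(ii)] Suppose also that in the tube $W\le Cr^2$, $\partial_tP\le Cr$, $\|\nabla^2P\|+|F''|\le C$ and $\|c''\|+|r''|\le C/r$. Then $\|\nabla^2\Phi\|$ is bounded in the tube by an absolute constant.
\end{itemize}
\end{lemma}
\begin{proof}
In the wall, let $u=(y-c)/\|y-c\|$ and write $\nabla_y\beta=-\zeta u$ with $\zeta\ge0$. Since $\|y-c\|\ge1$,
\[
u^T\nabla_y\Phi\ge-(1-\beta)+\beta/\sqrt2+\zeta W .
\]
This is at least $\frac12$ if $\beta\ge0.9$ or if $\zeta W\ge\frac32$. The latter holds when $0.1\le\beta\le0.9$, because then $\zeta\ge3/(2r)$. In the remaining case $\beta<0.1$ and $\zeta W<\frac32$. Since $|\partial_t\beta|\le\zeta(\|c'\|+|r'|)\le\zeta/4$, we get
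\[
\partial_t\Phi\ge(1-\beta)-\tfrac54\beta-\tfrac14\zeta W\ge0.9-0.125-0.375=\tfrac25 .
\]
In the rest of the tube $\Phi=F+\nu(y-c)$, so $\partial_t\Phi\le-\frac34$ when $F'=-1$. This proves (i).

For (ii), note that $\beta$ is a fixed radial function of $(y-c(t))/r(t)$ that is constant near the origin. The chain rule gives $\|\nabla\beta\|\le C/r$ and $\|\nabla^2\beta\|\le C/r^2$, independently of $d$. Also $W\le Cr^2$, $\|\nabla W\|\le Cr$ and $\|\nabla^2W\|\le C$. Now differentiate $\Phi=P-\beta W$ twice.
\end{proof}

\subsection{Nested blocks}
Put $N_0=1$ and $K_0=0$, and for $j\ge1$ put $K_j=\lceil2N_{j-1}^{1/4}\rceil$ and $N_j=K_jN_{j-1}$. For $j\ge0$ put
\[
r_j=2\sqrt{N_j},\qquad R_j=192^{j+1}N_j^{7/9},\qquad l_j=8R_j,\qquad \delta_j=\tfrac1{48}N_j^{-3/20}.
\]
Finally, let $h_0=3l_0$ and $h_j=K_jh_{j-1}+(K_j+3)l_j$. At level $j$, a room will have radius $R_j$ and last for time $h_j$, and the tube inside it will have radius at least $r_j$.

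\begin{lemma}[Separation of scales]\label{lem:scales}
For $j\ge0$ we have $r_j\le r_{j+1}\le\delta_jR_j$, and for $j\ge1$ we have $r_j\le R_{j-1}\le\delta_jR_j$. Moreover, $R_{j+1}\le CN_j$ and $h_j\le CN_j\leq Cr_j^2$ for all $j\geq 0$.
\end{lemma}
\begin{proof}
We have $2N_{j-1}^{5/4}\le N_j\le3N_{j-1}^{5/4}$ and $K_j\ge N_j^{1/5}$. Hence $r_{j+1}\le4N_j^{5/8}\le\delta_jR_j$, because $\frac58\le\frac79-\frac3{20}$. Similarly, $R_{j-1}/R_j\le N_j^{-7/45}/192\le\delta_j$. Next,
\[
R_j/N_{j-1}\le3\cdot192^{j+1}N_{j-1}^{-1/36},
\]
which is summable since $\log_2N_j\ge(5/4)^{j-1}$ for $j\geq1$. The last two claims follow from this and from $h_j/N_j\le h_{j-1}/N_{j-1}+32R_j/N_{j-1}$.
\end{proof}

A \emph{block of level $j$} is specified by a starting time $t_0$, a center $p\in\R^d$ and an outer landscape $b:\R^d\to\R$. It defines $\phi$ for $t_0\le t\le t_0+h_j$ as follows. Put $K=K_j$, $G=G_{t_0,l_j}$ and $a=2t_0+l_j$, and define the inner landscape
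\[
b^+=(1-\beta_{p,R_j})\,b+\beta_{p,R_j}\,\big(\nu(\cdot-p)-a\big).
\]
Draw independent vectors $z_1,\dots,z_{K+1}$. They are uniform in $B(0,R_j/4)$ if $j\ge1$, and the single vector $z_1$ is uniform on the sphere of radius $R_0/4$ if $j=0$. Put $p_k=p+z_k$. The point $e=p_{K+1}$ is the \emph{exit} of the block. The block consists of the consecutive phases
\[
\text{opening, move $1$, child $1$, \dots, move $K$, child $K$, move $K+1$, closing.}
\]
Each child lasts for time $h_{j-1}$ and each other phase for time $l_j$. Within a move or closing that starts at time $t_1$, we abbreviate $\lambda=\lambda((t-t_1)/l_j)$.
\begin{description}
\item[Opening.] $\phi=\Phi[t+b;\,p,R_j,-t+G]-G(t)\beta_{p,r_j}(y)$.
\item[Move $k$.] $\phi=\Phi[t+b^+;\,c,r,-t]$, where
\[
c(t)=(1-\lambda)e_{k-1}+\lambda p_k,\qquad r(t)=(1-\lambda)r_j+\lambda\bar r_k .
\]
Here $e_0=p$, $\bar r_k=R_{j-1}$ for $k\le K$, and $\bar r_{K+1}=r_{j+1}$.
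\item[Child $k$.] This is a block of level $j-1$ with center $p_k$, outer landscape $b^+$ and fresh independent draws. Its exit is denoted by $e_k$.
\item[Closing.] $\phi=\Phi[t+(1-\lambda)b^++\lambda b;\,e,r_{j+1},-t]$.
\end{description}
In words, the opening turns a wide tube into a room and starts a thin tube at its center. The thin tube visits $K$ smaller rooms and then goes to the exit. The closing removes the room and leaves the tube.

The hard function is given by a \emph{root} block of level $J\ge1$ with $t_0=0$ and $p=0$, modified in three ways.
\begin{itemize}
\item The number $K$ of children may be any integer with $1\le K\le K_J$.
\item The bump $\beta_{p,R_J}$ is replaced by the constant $1$, so no outer landscape is needed. The opening formula becomes $-t+\nu(y)+G(t)(1-\beta_{0,r_J}(y))$, and it is also used for $t<0$.
\item Let $t_*$ be the end of the last move. The closing is replaced by a \emph{terminal phase}, in which $\phi=\Phi[t+b^+;\,e,r_{J+1},-t+G_{t_*,l_J}]$ for all $t\ge t_*$.
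\end{itemize}

\begin{lemma}[Properties of the hard function]\label{lem:props}
There are absolute constants $L_0$ and $C_3$ such that, for every outcome of the draws, $\phi$ is $C^2$ and the following hold.
\begin{itemize}
\item[(a)] During any block of level $j$ other than the root, $\phi(t,y)=t+b(y)$ whenever $\|y-p\|\ge R_j$.
\item[(b)] $\|\nabla^2\phi\|\le L_0$ everywhere.
\item[(c)] $\|\nabla\phi(t,y)\|\ge\frac25$ unless $t\ge t_*$ and $y$ is within $r_{J+1}$ of the exit of the root.
\item[(d)] $\phi(0)-\inf\phi\le C_3KN_{J-1}$, where $K$ is the number of children of the root.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Containment.} In a block of level $j$, the points $p_k$ and $e_k$ lie within $(1+\delta_j)R_j/4$ of $p$. By Lemma~\ref{lem:scales}, the radii $r(t)$ and $\bar r_k$ lie in $[r_j,\delta_jR_j]$. Hence the cross-sections of the tubes in the moves and in the last phase, and the balls $B(p_k,R_{j-1})$, all lie in $B(p,R_j/2)$. On that ball $b^+=\nu(\cdot-p)-a$. Statement (a) follows by induction on $j$. A move changes $c$ and $r$ by at most $R_j$ in total, so $\|c'\|+|r'|\le\frac14$ and $\|c''\|+|r''|\le C/R_j$.

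\emph{Junctions.} For $t\le t_0$, the opening formula equals $\Phi[t+b;p,R_j,-t]$. For $t\ge t_0+l_j$ we have $G=2t-a$, and it equals $\Phi[t+b^+;p,r_j,-t]$, because $\beta_{p,R_j}=1$ on the support of $\beta_{p,r_j}$. The closing ends with $\Phi[t+b;e,r_{j+1},-t]$. Thus at every junction both adjacent formulas agree, to second order, with one tube function having constant center, radius and landscape. So $\phi$ is $C^2$.

\emph{Depths.} For $t_0+l_j\le t\le t_0+h_j$ we have $8R_j\le G(t)\le2h_j$. Since $\nu$ is $1$-Lipschitz, for such $t$ and for $y,c\in B(p,R_j/2)$,
\begin{equation}\label{eq:depth}
[t+b^+(y)]-[-t+\nu(y-c)]=G(t)+\nu(y-p)-\nu(y-c)\in[R_j,3h_j].
\end{equation}
Let $\tilde G$ be the ramp of a child or of the terminal phase. Then $G-\tilde G$ is nondecreasing, equals $G$ until $\tilde G$ starts to rise, and is constant once $\tilde G$ has slope $2$. So it lies in $[8R_j,2h_j]$ for all $t\geq t_0+l_j$, and the bounds in \eqref{eq:depth} also hold with the floor $-t+\tilde G$ in place of $-t$. Apply this to the parent of a block of level $j$. For $t\ge t_0$ and $y\in B(p,R_j)$ we obtain
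\begin{equation}\label{eq:depth2}
W_0(t,y):=[t+b(y)]-[-t+G(t)+\nu(y-p)]\in[R_{j+1},3h_{j+1}].
\end{equation}
Moreover, on this ball $b$ is a translate of $\nu$ plus a constant.

\emph{Backgrounds.} For $t\ge t_0+l_j$, the function $W_0$ does not depend on $t$, and $b-b^+=\beta_{p,R_j}W_0$. Since $h_{j+1}\le Cr_{j+1}^2\le CR_j^2$, on $B(p,R_j)$ we have
\[
0\le b-b^+\le Cr_{j+1}^2,\qquad\|\nabla(b-b^+)\|\le CR_j,\qquad\|\nabla^2b^+\|\le C .
\]
Outside this ball $b^+=b$. Hence every landscape has Hessian of norm at most $C$ everywhere, with a constant that does not grow with the depth of nesting. It follows that the background $P=t+b^++\lambda(b-b^+)$ of the closing satisfies $1\le\partial_tP\le Cr_{j+1}$ and $\|\nabla^2P\|\le C$. All other backgrounds have $\partial_tP=1$. This proves (b) and (c) outside the tubes.

\emph{Tubes.} In each tube $\|\nabla_yP\|\le1$, because the landscapes involved are cones there. In a move and in the terminal phase, $r_j\le r\le R_j\le W\le3h_j$. In a closing, $r=r_{j+1}$ and $R_j\le W\le3h_j+3h_{j+1}$. For the first term of an opening, $r=R_j$ and $W=W_0$. In every case $r\le W\le Cr^2$, so both parts of Lemma~\ref{lem:tube} apply.

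It remains to treat the inner part of an opening, that is, $\|y-p\|\le R_j/2$, or all $y$ for the root. There
\[
\phi=-t+\nu(y-p)+G(t)\big(1-\beta_{p,r_j}(y)\big).
\]
The Hessian is bounded since $G\le l_j\le Cr_j^2$. If $\|y-p\|\le1$, then $\partial_t\phi=-1$. Otherwise the radial derivative is at least $1/\sqrt2$. This proves (b) and (c).

\emph{Gap.} After an opening, $t+\nu(y-p)-a=-t+G+\nu(y-p)\ge-t$. By induction from the root, all backgrounds are at least $-t$, and so are all floors. Hence $\phi\ge-t$ everywhere. For $t\ge t_*+l_J$ we have $\partial_t\phi=1$. Since $\phi(0)=1$, the gap is at most
\[
1+t_*+l_J=1+Kh_{J-1}+(K+3)l_J\le C_3KN_{J-1}.\qedhere
\]
\end{proof}

\section{Lower bound on the number of oracle calls.}\label{sec:lower}

\begin{theorem}\label{thm:lower}
There are absolute constants $c_0,T_0>0$ with the following property. Let $n\ge8$ and $T=LD/\epsilon^2\ge T_0$. For every randomized algorithm there is a function $\phi$ satisfying Assumption~\ref{as:phi} such that, with the exact oracle $f=\phi$,
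\[
\mathbb P\{\Ce>c_0\,nT\}\ge\tfrac12 .
\]
\end{theorem}

The proof uses a game played on one block, with $t_0$, $p$ and $b$ known. In each round the player names a query $(t,y)$ and a guess $\hat e\in\R^d$. The player then learns $\phi(t,y)$ if $t$ belongs to the block, and nothing otherwise. For the root, all times belong to the block. In a block of level $j$, a guess \emph{wins} if $\|\hat e-e\|\le3r_{j+1}$. Let $\tau$ be the first round with a winning guess.

Put $Q_0=\lceil d/32\rceil$. Let $Q$ be $Q_0$ times the number of blocks of level $0$ contained in the given block, so that $Q=Q_0N_j$ except possibly at the root. We call the block \emph{$\theta$-hard} if every player has
\[
\E\min\{\tau,Q\}\ge\theta Q .
\]
By conditioning on the seed, it suffices to consider deterministic players.

The first lemma below supplies the factor $n$. As in \cite{XY}, it treats an exact function value as one linear measurement. The second shows that the costs of the children add up.

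\begin{lemma}[Cost of the smallest blocks]\label{lem:leaf}
Every block of level $0$ is $\frac78$-hard.
\end{lemma}
\begin{proof}
The only draw is $z=z_1$, which is uniform on the sphere of radius $48$. The value $\phi(t,y)$ depends on $z$ only through $\|y-p-\lambda z\|$ for a known $\lambda$, and hence only through $(y-p)^Tz$. In each round, tell the player this number and also $(\hat e-p)^Tz$.

In the first $Q_0-1$ rounds the player then makes at most $2(Q_0-1)\le d/16$ linear measurements of $z$. After orthogonalizing and padding, we may assume that there are exactly $2(Q_0-1)$ of them, along orthonormal directions, each determined by the earlier outcomes. Given the earlier outcomes, the unmeasured component of $z$ is uniform on a sphere in the orthogonal complement. So the outcomes have the same joint law as the first $2(Q_0-1)$ coordinates of $z$. If $\Pi$ projects onto the span of the directions, then $\E\|\Pi z\|^2\le48^2/16$.

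A winning guess in these rounds puts $z$ within $3r_1=\sqrt{72}$ of that span, which forces $\|\Pi z\|^2\ge48^2/2$. By Markov's inequality, $\mathbb P\{\tau<Q_0\}\le\frac18$.
\end{proof}

\begin{lemma}[Costs of children add up]\label{lem:chain}
Let $j\ge1$. If all blocks of level $j-1$ are $\theta$-hard, then every block of level $j$, including a root, is $(\theta-\pi_j)$-hard, where $\pi_j=2Q_0N_j(12\delta_j)^d$.
\end{lemma}
\begin{proof}
Let the block have $K$ children and put $q=Q_0N_{j-1}$, so that $Q=Kq$. Let $\omega_k$ collect all draws made inside child $k$. The variables $z_1,\dots,z_{K+1},\omega_1,\dots,\omega_K$ are independent, and $e_k-p_k$ is a function of $\omega_k$.

For times after the opening, let $P$ be the background of the current phase, with $P=t+b^+$ during the children. It does not depend on the draws. Let $\mathcal T$ be the union of the tubes of the moves and of the last phase, together with the points $(t,y)$ such that $t$ belongs to some child $i$ and $\|y-p_i\|\le R_{j-1}$. By Lemma~\ref{lem:props}(a), after the opening $\phi=P$ outside $\mathcal T$.

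\emph{A simulated game.} We run the player through stages $k=1,\dots,K$. In stage $k$, call a query \emph{late} if its time belongs to the block and is after the end of child $k$. Call a late query \emph{near} if its time lies in move $k+1$ and has $\lambda\le r_j/(2\bar r_{k+1})$. Queries are answered as follows.
\begin{itemize}
\item A query that is not late is answered as in the true game.
\item A near query in $\mathcal T$ is answered correctly and ends the stage.
\item Every other late query is answered with the value of $P$.
\end{itemize}
A stage also ends after $q$ rounds. Let $S\le Q$ be the total number of rounds.

The \emph{free run} of stage $k$ starts from the same history, lasts exactly $q$ rounds, and answers all late queries with $P$. The queries and guesses of stage $k$ form an initial segment of those of its free run. By induction, the history before stage $k$ is determined by $z_1,\dots,z_k$ and $\omega_1,\dots,\omega_{k-1}$. The free run is determined by these variables and $\omega_k$.

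\emph{The stages are long.} Fix all variables except $\omega_k$. The free run then defines a player for child $k$, since all its queries outside that child can be answered from the fixed data. On a near query $(t,y)$, let this player guess $(y-\lambda p_{k+1})/(1-\lambda)$. On other queries, let it guess arbitrarily. A near query in $\mathcal T$ has $\lambda\le\frac12$ and
\[
\|y-(1-\lambda)e_k-\lambda p_{k+1}\|\le r(t)\le\tfrac32r_j .
\]
The guess is then within $3r_j$ of $e_k$, so it wins the game of the child. Hence stage $k$ lasts at least $\theta q$ rounds in expectation, and $\E S\ge\theta Q$.

\emph{Shortcuts are rare.} Call a round of the free run of stage $k$ \emph{lucky} if its guess wins, or if its query is late, not near, and in $\mathcal T$. Condition on $z_1,\dots,z_k$ and on all the $\omega_i$. This fixes the round, while $z_{k+1},\dots,z_{K+1}$ remain independent and uniform in $B(0,R_j/4)$. We claim that each of the two events confines one of these vectors, given the others, to a ball of radius at most $3\delta_jR_j$.
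\begin{itemize}
\item For a winning guess, and for a query in a later child or in the last phase, this is immediate from Lemma~\ref{lem:scales}.
\item In move $i+1$ with $i>k$, the center is $p+(1-\lambda)(z_i+e_i-p_i)+\lambda z_{i+1}$. One of the two weights is at least $\frac12$, and $r(t)\le\delta_jR_j$.
\item In move $k+1$, a query that is not near confines $z_{k+1}$ to a ball of radius $r(t)/\lambda\le r_j/\lambda+\bar r_{k+1}\le3\bar r_{k+1}$.
\end{itemize}
Comparing volumes, a round is lucky with probability at most $2(12\delta_j)^d$. The free runs have $Q\le Q_0N_j$ rounds in all, so some round is lucky with probability at most $\pi_j$.

If no round is lucky, then all simulated answers are correct and none of the first $S$ guesses wins. In that case the true game coincides with the simulation for $S$ rounds, and $\min\{\tau,Q\}\ge S$. Therefore $\E\min\{\tau,Q\}\ge\E S-\pi_jQ\geq(\theta-\pi_j)Q$.
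\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Since $d\ge7$, $Q_0\le d$ and $N_j\ge2^j$,
\[
\sum_{j\ge1}\pi_j\le2d\,4^{-d}\sum_{j\ge1}N_j^{1-3d/20}\le2d\,4^{-d}\sum_{j\ge1}2^{-j/20}\le58\,d\,4^{-d}\le\tfrac18 .
\]
By Lemmas~\ref{lem:leaf} and~\ref{lem:chain}, every root is $\frac34$-hard. This implies $\mathbb P\{\tau>Q/2\}\ge\frac12$.

Put $T_0=9L_0C_3$ and $X=T/T_0\ge1$. Choose $J$ with $N_{J-1}\le X<N_J$, and let $K=\lfloor X/N_{J-1}\rfloor$. Then $1\le K\le K_J$ and $X/2\le KN_{J-1}\le X$, so $Q\ge dX/64$. Let $\phi$ be the random function given by this root, and set
\[
\tilde\phi(x)=\frac{L\alpha^2}{L_0}\,\phi\Big(\frac{x-x_0}\alpha\Big),\qquad\alpha=\frac{3L_0\epsilon}L .
\]
By Lemma~\ref{lem:props}, $\tilde\phi$ has an $L$-Lipschitz gradient and gap at most $9L_0C_3X\epsilon^2/L=D$. Also $\nabla\tilde\phi=3\epsilon\nabla\phi$ at corresponding points.

An algorithm run on $\tilde\phi$ defines a player, who guesses $\hat e=y$ at each rescaled query $(t,y)$. By Lemma~\ref{lem:props}(c), this guess wins whenever $\|\nabla\tilde\phi\|\le\epsilon$ at the query. Hence $\Ce\ge\tau$, and $\Ce>dX/128$ with probability at least $\frac12$ over the draws and the seed. Some outcome of the draws then has the same property over the seed alone. Since $d\geq n/2$, we may take $c_0=1/(256T_0)$.
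\end{proof}

The exact oracle satisfies Assumption~\ref{as:f} for every $\epsilon_f\geq0$. Combining Theorem~\ref{thm:lower} with Corollary~\ref{cor:upper} gives our main conclusion.

\begin{corollary}
For $n\ge8$, $T\ge T_0$ and $\epsilon\ge\Omega(\sqrt{nL\epsilon_f})$, the worst-case oracle complexity of \eqref{eq:prob} is
\[
\Theta\Big(\frac{nLD}{\epsilon^2}\Big),
\]
for deterministic and for randomized algorithms. It is attained by Algorithm~\ref{alg}.
\end{corollary}

In particular, the random subspace bounds of \cite{CS,CSS,CR} with constant subspace dimension are tight in $n$ and $\epsilon$. The construction also applies when gradients are available.

\begin{corollary}\label{cor:gd}
If the oracle returns both $\phi(x)$ and $\nabla\phi(x)$, then Theorem~\ref{thm:lower} holds with $c_0T$ in place of $c_0nT$. Thus gradient descent is optimal up to a constant factor in every dimension $n\ge8$.
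\end{corollary}
\begin{proof}
Take $Q_0=1$. Blocks of level $0$ are then trivially $1$-hard. The proof of Lemma~\ref{lem:chain} is unchanged if the simulation returns $\nabla P$ together with $P$, since $\nabla\phi=\nabla P$ outside $\mathcal T$. The rest follows as before, with $Q\ge X/2$.
\end{proof}

The unbounded domain is essential here. On the unit cube, the exponent of $1/\epsilon$ is below $2$ in every fixed dimension \cite{Vav}.

\section{The noise threshold for deterministic methods.}\label{sec:noise}
We finally show that the condition $\epsilon\ge\Omega(\sqrt{nL\epsilon_f})$ in Corollary~\ref{cor:upper} cannot be relaxed much without randomization. We use the standard estimate
\[
\mathbb P\{|v^Tu|>\kappa\}\le2e^{-n\kappa^2/2}\qquad(0\le\kappa<1),
\]
where $u$ is a fixed unit vector and $v$ is uniform on the unit sphere of $\R^n$ \cite[Lemma 2.2]{Ball}.

\begin{theorem}\label{thm:noise}
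Let $N\ge2$, $n\ge16\log N$, $T\ge72$ and $\epsilon\le\frac1{12}\sqrt{nL\epsilon_f/\log N}$. For every deterministic algorithm there are $\phi$ and $f$ satisfying Assumptions~\ref{as:phi} and~\ref{as:f} for which $\Ce>N$.
\end{theorem}
\begin{proof}
Let $\alpha=12\epsilon/L$, and let $\alpha\xi_1,\dots,\alpha\xi_N$ be the first $N$ points evaluated when every answer is $0$. Put $\kappa=2\sqrt{\log N/n}\le\frac12$. By a union bound over the pairs, there is a unit vector $v$ with $|v^T(\xi_i-\xi_j)|\le\kappa\|\xi_i-\xi_j\|$ for all $i,j$. Then
\[
\psi_0(x)=\min_i\{v^T\xi_i+\kappa\|x-\xi_i\|\}
\]
is $\kappa$-Lipschitz and satisfies $\psi_0(\xi_i)=v^T\xi_i$. We smooth it by the method of Lasry and Lions \cite{LL}:
\[
\psi_1(x)=\inf_w\{\psi_0(w)+\tfrac14\|x-w\|^2\},\qquad
\psi_2(x)=\sup_w\{\psi_1(w)-\tfrac12\|x-w\|^2\}.
\]
Both functions are $\kappa$-Lipschitz. Since $\psi_0-\kappa^2\le\psi_1\le\psi_0$ and $\psi_1\le\psi_2\le\psi_1+\kappa^2/2$, we have $|\psi_2-\psi_0|\le\kappa^2$. The function $\psi_2+\frac12\|\cdot\|^2$ is convex, as a supremum of affine functions. Also
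\[
\psi_2(x)-\tfrac12\|x\|^2=\sup_w\big\{\psi_1(w)-\tfrac14\|w\|^2-\|x-\tfrac12w\|^2\big\}
\]
is concave, because the expression in braces is jointly concave in $(x,w)$. Hence $\nabla\psi_2$ exists and is $1$-Lipschitz.

Let $u(x)=v^Tx-\psi_2(x)$. Then $\frac12\le\|\nabla u\|\le\frac32$ everywhere, and $|u(\xi_i)|\le\kappa^2\le\frac14$. The gradient of $\sin u$ is $4$-Lipschitz, so
\[
\phi(x)=\frac{36\epsilon^2}L\sin u(x/\alpha)
\]
satisfies Assumption~\ref{as:phi}. At each of the $N$ points,
\[
|\phi|\le\frac{36\epsilon^2\kappa^2}L\le\epsilon_f,\qquad\|\nabla\phi\|\ge\tfrac32\epsilon\cos\tfrac14>\epsilon .
\]
Let $f=0$ at these points and $f=\phi$ elsewhere. With this oracle the algorithm evaluates exactly these points first, and none of them is $\epsilon$-stationary.
\end{proof}

Taking $N=\cO(nT)$ shows that, when $n\ge16\log N$, a deterministic method with the optimal number of evaluations can improve on the noise threshold of Algorithm~\ref{alg} by a factor of at most $\cO(\sqrt{\log(nT)})$.

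\begin{thebibliography}{99}
\bibitem{Ball} K.~Ball. An elementary introduction to modern convex geometry. In \emph{Flavors of Geometry}, MSRI Publications 31, 1--58, 1997.
\bibitem{BM} S.~Bubeck and D.~Mikulincer. How to trap a gradient flow. \emph{Conference on Learning Theory}, 2020.
\bibitem{CDHS} Y.~Carmon, J.~C. Duchi, O.~Hinder and A.~Sidford. Lower bounds for finding stationary points I. \emph{Math. Program.}, 184:71--120, 2020.
\bibitem{CR} C.~Cartis and L.~Roberts. A note on the complexity of random subspace model-based methods for derivative-free optimization. arXiv:2608.17307, 2026.
\bibitem{CS} A.~Chaudhry and K.~Scheinberg. On complexity of model-based derivative-free methods. \emph{Proc. ICM 2026}, vol.~7, 208--228. arXiv:2510.14935.
\bibitem{CSS} A.~Chaudhry, K.~Scheinberg and S.~Sun. Powell-style model-based derivative-free optimization with complexity guarantees. arXiv:2609.09441, 2026.
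\bibitem{CBS} S.~Chewi, S.~Bubeck and A.~Salim. On the complexity of finding stationary points of smooth functions in one dimension. \emph{Algorithmic Learning Theory}, 2023.
\bibitem{CSV} A.~R. Conn, K.~Scheinberg and L.~N. Vicente. \emph{Introduction to Derivative-Free Optimization}. SIAM, 2009.
\bibitem{DG} N.~Doikov and G.~N. Grapiglia. First and zeroth-order implementations of the regularized Newton method with lazy approximated Hessians. \emph{J. Sci. Comput.}, 2025.
\bibitem{Gra} G.~N. Grapiglia. Quadratic regularization methods with finite-difference gradient approximations. \emph{Comput. Optim. Appl.}, 85:683--703, 2023.
\bibitem{HZ} A.~Hollender and M.~Zampetakis. The computational complexity of finding stationary points in non-convex optimization. \emph{Conference on Learning Theory}, 2023. arXiv:2310.09157.
\bibitem{LL} J.-M. Lasry and P.-L. Lions. A remark on regularization in Hilbert spaces. \emph{Israel J. Math.}, 55:257--266, 1986.
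\bibitem{PTJ} Y.~Peng, Z.~Tang and W.~Jia. Lower bounds for smooth nonconvex zeroth-order optimization: the price of determinism under low curvature trace. arXiv:2610.27550, 2026.
\bibitem{UOBYQA} M.~J.~D. Powell. UOBYQA: unconstrained optimization by quadratic approximation. \emph{Math. Program.}, 92:555--582, 2002.
\bibitem{NEWUOA} M.~J.~D. Powell. The NEWUOA software for unconstrained optimization without derivatives. Report DAMTP 2004/NA08, University of Cambridge, 2004.
\bibitem{ST} K.~Scheinberg and Ph.~L. Toint. Self-correcting geometry in model-based algorithms for derivative-free unconstrained optimization. \emph{SIAM J. Optim.}, 20:3512--3532, 2010.
\bibitem{Vav} S.~A. Vavasis. Black-box complexity of local minimization. \emph{SIAM J. Optim.}, 3:60--80, 1993.
\bibitem{XY} Y.~Xia and X.-T. Yuan. On global joint lower bounds in zeroth-order nonconvex optimization. arXiv:2610.19652, 2026.
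\bibitem{ZSS} H.~Zhou, M.~Sugiyama and T.~Suzuki. Finding stationary points under higher-order smoothness: trapping algorithms and first-order lower bounds. arXiv:2610.02791, 2026.
\end{thebibliography}

\end{document}
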